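\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\mz}{\mathbb Z}
\newcommand{\mr}{\mathbb R}
\newcommand{\mh}{\mathbb H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\sA}{\mathsf A}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Cusp forms on vertical geodesics]{Equidistribution of Hecke--Maass cusp forms on almost every vertical geodesic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the full sequence of Hecke--Maass cusp forms for $SL_2(\mz)$ equidistributes along the geodesic joining $\infty$ to $x$, for every real $x$ outside a set of Hausdorff dimension zero. For these $x$ this establishes Young's restricted QUE conjecture, with no hypothesis on $L$-functions and no exceptional forms.

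As an application, the number of sign changes on any segment of such a geodesic tends to infinity.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background and previous results}
Let $u_j$ run over the real-valued Hecke--Maass cusp forms for $\Gamma=SL_2(\mz)$, with Laplace eigenvalues $1/4+T_j^2$, normalized by
\[
\int_{\Gamma\backslash\mh}|u_j(z)|^2\frac{dx\,dy}{y^2}=\frac{\pi}{3}.
\]
The quantum unique ergodicity (QUE) theorem of Lindenstrauss \cite{Lin} and Soundararajan \cite{Sound} says that $|u_j|^2$ tends weakly to $1$. A curve has no area, so this does not determine the mass of $u_j$ along it. The restriction theorems of Toth and Zelditch \cite{TZ} and of Dyatlov and Zworski \cite{DZ} give equidistribution along generic curves on compact ergodic surfaces, but only after a subsequence of density zero is discarded. For individual forms, Ghosh, Reznikov, and Sarnak \cite{GRS} proved upper and lower bounds on special curves.

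Young proved asymptotic formulas for the Eisenstein series on the imaginary axis \cite{Y1}, and later on every vertical geodesic \cite{Y2}. He conjectured an analog for cusp forms \cite[Conjecture 1.3]{Y2}. The conjecture has a secondary term governed by rational approximations to $2x$. For fixed irrational $x$ this term tends to zero, and the prediction is
\begin{equation}\label{eq:main}
\lim_{j\to\infty}\int_{y_1}^{y_2}|u_j(x+iy)|^2\frac{dy}{y}=\log\frac{y_2}{y_1}\qquad(0<y_1<y_2).
\end{equation}

Sun and Zhang have treated the case $x=0$ of Young's conjecture under the generalized Lindel\"of hypothesis \cite{SZ1}, and have studied its variance over the spectrum \cite{SZ2}. On the surface itself, QUE is now known with a logarithmic rate, by independent work of Huang, Thorner, and Zenz (see \cite{Huang,Zenz}), and Zhu \cite{Zhu} has evaluated the fourth moment. To our knowledge, no fixed geodesic was known unconditionally to carry an asymptotic formula for the full sequence of cusp forms.

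\subsection{The main asymptotic result}
\begin{theorem}\label{thm:main}
There is a set $\cE\subset\mr$ of Hausdorff dimension zero such that \eqref{eq:main} holds for every $x\notin\cE$ and all $0<y_1<y_2$.
\end{theorem}

The proof also gives information about a prescribed $x$. Call $x$ \emph{Diophantine} if there is a $\mu$ such that $\|qx\|\gg q^{-\mu}$ for all $q\geq1$. Every irrational algebraic number is Diophantine. Call a form $u$ with spectral parameter $T$ \emph{typical} if
\[
L(s,\operatorname{sym}^2u)\neq0\quad\text{for}\quad |s-1|\leq(\log T)^{-0.55}.
\]

\begin{theorem}\label{thm:typical}
For every Diophantine $x$, the limit \eqref{eq:main} holds along the typical forms. The number of atypical forms with $T\leq X$ is $O(\exp(C(\log X)^{0.45}))$, where $C$ is absolute.
\end{theorem}

\subsection{Sign changes}
Young also conjectured that the nodal set of a cusp form of large eigenvalue crosses a given vertical segment, apart from the segments on or very near the lines where odd forms vanish. For $x\notin\cE$ we obtain this as a by-product.

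\begin{corollary}\label{cor:signs}
Let $x\notin\cE$ and $0<y_1<y_2$. The number of sign changes of $u_j(x+iy)$ on $y_1<y<y_2$ tends to infinity with $j$.
\end{corollary}

\subsection{Overview}
Fix a real $\psi\in C_c^\infty(0,\infty)$. As in \cite{Y1,Y2}, we start from Parseval's formula:
\begin{equation}\label{eq:parseval}
\int_0^\infty\psi^2(y)|u(x+iy)|^2\frac{dy}y=\int_{\mr}|F(t)|^2\frac{dt}{2\pi},\qquad
F(t)=\int_0^\infty\psi(y)u(x+iy)y^{it}\frac{dy}y.
\end{equation}
In Section \ref{sec:exceptional} we attach to each form a set $\cE(u)\subset\mr$, which is independent of $\psi$ and empty when $u$ is typical. We let $\cE$ consist of the numbers that are not Diophantine or that lie in infinitely many $\cE(u_j)$, and we show that $\cE$ has dimension zero. In the next two propositions $x$ is a fixed Diophantine number, and $T\to\infty$ through forms with $x\notin\cE(u)$.

\begin{proposition}[The bulk]\label{prop:bulk}
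For $V\in C_c^\infty(-1,1)$,
\[
\int_\mr V(t/T)|F(t)|^2\frac{dt}{2\pi}\longrightarrow
\int_{-1}^1\frac{V(\tau)\,d\tau}{\pi\sqrt{1-\tau^2}}\int_0^\infty\psi^2(y)\frac{dy}y .
\]
\end{proposition}

\begin{proposition}[The edge]\label{prop:edge}
For $0<\eta<1/100$,
\[
\limsup\int_{|t|\geq(1-\eta)T}|F(t)|^2dt\ll_{x,\psi}(\log(1/\eta))^{-0.01}.
\]
\end{proposition}

Together these extend Proposition \ref{prop:bulk} to every bounded continuous $V$ on $\mr$. Taking $V=1$, and approximating an interval from both sides by functions $\psi^2$, gives the limits in Theorems \ref{thm:main} and \ref{thm:typical}.

There are $\asymp X^2$ forms with $T\leq X$, and a single form can misbehave on an interval of $x$ of length $1/T$. Thus it is far from enough to handle a family of density one. We have to exclude every bad Diophantine $x$ for all but a very few forms. Zero density estimates are strong enough for this, but they say little about the distribution of the Hecke eigenvalues. In particular we cannot assume the Sato--Tate type behavior that makes Holowinsky's sieve \cite{Hol} effective. Two estimates for general sequences take its place.

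The first controls the interaction of positive and negative Fourier modes in the bulk.

\begin{proposition}\label{prop:twist}
Fix an irrational $\vartheta$ and an integer $h\geq1$. Then
\[
\sum_{n\leq X}f(n)g(n+h)e(n\vartheta)=o(X),
\]
uniformly over multiplicative functions with $|f|,|g|\leq1$.
\end{proposition}

The edge leads to exponential sums over intervals of length $Y$, and we must sum their mean squares over dyadic $Y$. The usual bilinear method, as in \cite{MRT}, needs a prime factor smaller than $Y$. The integers with no such factor can contribute $1/\log Y$, which is not summable. The second estimate allows prime factors much larger than $Y$.

\begin{proposition}\label{prop:bilinear}
For each Diophantine $x$ there are $\kappa,Y_0>0$ with the following property. Let $Y\geq Y_0$, $P\geq2Y$ and $N$ be integers with
\[
\log P\leq Y^\kappa,\qquad(\log P)^2\leq\kappa\log Y\log N.
\]
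There is a set $\cB$ of at most $N/Y$ integers such that, for all sequences $\alpha_p$ supported on the primes in $(P,2P]$ and all sequences $\beta_k$,
\[
\sum_{\substack{1\leq m\leq N\\ m\notin\cB}}\Big|\frac1Y\sum_{m<pk\leq m+Y}\alpha_p\beta_ke(pkx)\Big|^2\ll Y^{-\kappa}\|\alpha\|_2^2\|\beta\|_2^2.
\]
\end{proposition}

In both proofs we multiply by auxiliary primes, so that exchanging a prime factor becomes a move of short range, and then take a high trace. Divisibility graphs were used for two-point correlations by Tao \cite{Tao}, and the trace method on them is due to Helfgott and Radziwi\l\l{} \cite{HR}; see also Pilatte \cite{Pil}. Irrational twists with logarithmic averages were treated by Frantzikinakis and Host \cite{FH}. The untwisted two-point problem with ordinary averages was recently solved in \cite{OAI}. We need a twist and uniformity in $f$ and $g$, and we give a self-contained proof.

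Our sieve bounds use the eighth moment of the Hecke eigenvalues in the manner of \cite{Huang,Zenz}. The truncation in Section \ref{sec:off} also appears in \cite{Zhu}, as does the idea of splitting by prime factors to gain a summable power of a logarithm.

We prove Propositions \ref{prop:bulk}, \ref{prop:twist}, \ref{prop:edge}, and \ref{prop:bilinear} in Sections \ref{sec:bulk}--\ref{sec:bilinear}, in that order, and Corollary \ref{cor:signs} in Section \ref{sec:signs}.

\subsection{Remarks on the exceptional set}
We do not prove Young's conjecture for every $x$. The set $\cE$ contains the rationals, and the proof does not exhibit a particular number outside $\cE$. The obstacle is a hypothetical form whose eigenvalues $\lambda(p)$ are very small for most $p\leq T^{1/2}$. Its coefficients would be concentrated on primes, where neither general estimate applies. We can show that such forms are very rare, but not that they are absent.

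\section{Notation and initial developments}
\subsection{Notation}
We write $e(x)=e^{2\pi ix}$, and $\|x\|$ is the distance to $\mz$. The letter $p$ denotes a prime, and $c,C$ are positive absolute constants. Let $u$ have large spectral parameter $T$, Hecke eigenvalues $\lambda(n)$ and parity $\delta=\pm1$. Put
\[
\cL=\log T,\qquad L_1=L(1,\operatorname{sym}^2u),\qquad a(n)=\lambda(n)/\sqrt{L_1}.
\]
For a constant $\epsilon$ of modulus one, the Fourier expansion is
\begin{equation}\label{eq:fourier}
u(x+iy)=\epsilon\Big(\frac{2\pi y\cosh\pi T}{3}\Big)^{1/2}\sum_{n\geq1}a(n)\big(e(nx)+\delta e(-nx)\big)K_{iT}(2\pi ny).
\end{equation}

\subsection{Miscellaneous lemmas}
The Satake parameters at $p$ have modulus at most $p^{7/64}$ \cite[Appendix 2]{Kim}, so $|\lambda(p^j)|\leq(j+1)p^{7j/64}$. We use this freely for prime powers. We also quote
\begin{gather}
\sum_{n\leq X}a(n)^2\ll X(1+T/X)^{0.51}\qquad(X\geq1),\label{eq:RS}\\
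\sum_{p\leq T^2}\frac{\lambda(p)^8\log p}{p}\ll\cL,\qquad
\exp\Big(\sum_{p\leq T^2}\frac{\lambda(p)^2}p\Big)\ll L_1\cL.\label{eq:primes}
\end{gather}
The bound \eqref{eq:RS} is \cite[Theorem 3.2]{Iw} for $X\geq T$, and then follows for $X<T$ from \cite[Theorem 3]{Sound}. The bounds \eqref{eq:primes} follow from \cite{Kim,HL,ST}, and are stated in this form in \cite[Lemma 3.1]{Zenz}.

Let $X\leq T^2$ and let $\cP$ be a set of primes up to $T^2$. Bounding by Euler products gives
\begin{equation}\label{eq:euler}
\sum_{\substack{n\leq X\\ p|n\Rightarrow p\notin\cP}}\frac{a(n)^2}n\ll\cL\exp\Big(-\sum_{p\in\cP}\frac{\lambda(p)^2}p\Big),\qquad
\sum_{n\leq X}a(n)^4\ll Xe^{C\sqrt\cL}.
\end{equation}
For the second bound, note that $\sum_{p\leq T^2}\lambda(p)^4/p\ll\sqrt\cL$ by Cauchy's inequality. The first bound shows that $\sum_{n\leq X}a(n)^2\ll X\cL$.

Write $n_1$ for the product of the primes exactly dividing $n$. The sum of $\lambda(q)^2q^{-9/10}$ over squarefull $q$ is $O(1)$, so
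\begin{equation}\label{eq:squarefull}
\sum_{n\leq X,\ n/n_1>Q}a(n)^2\ll X\cL Q^{-1/10}.
\end{equation}

For $U\leq T^2$, the inequality $2\lambda(p)^2\lambda(p')^2\leq\lambda(p)^4+\lambda(p')^4$ and \eqref{eq:primes} give
\[
\sum_{pp'\leq U}\lambda(p)^2\lambda(p')^2\log p\log p'\ll U\cL.
\]
Hence, for any set $\mathcal M$ of integers,
\begin{equation}\label{eq:twoprimes}
\sum_{n\leq X}a(n)^2\sum_{\substack{pp'|n_1\\ n/pp'\in\mathcal M}}\log p\log p'\ll X\cL\sum_{m\leq X,\ m\in\mathcal M}\frac{a(m)^2}m.
\end{equation}
When we apply this we use the elementary bound
\begin{equation}\label{eq:logs}
\sum_{pp'|s}\log p\log p'\geq\log s\,\log(s/Q),
\end{equation}
valid for squarefree $s$ with no prime factor above $Q$.

\begin{lemma}\label{lem:typical}
There are $O(\exp(C(\log X)^{0.45}))$ atypical forms with $T\leq X$. If $u$ is typical and $\log Q\geq\cL^{0.6}$, then
\[
\sum_{\exp(\cL^{0.6})<p\leq Q}\frac{\lambda(p)^2}p\geq\log\frac{\log Q}{\cL^{0.6}}-O(1).
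\]
\end{lemma}
\begin{proof}
At level one the lifts $\operatorname{sym}^2u$ are cuspidal, and they are distinct by \cite[Theorem 4.1.2]{Ram}. Their analytic conductors are $O(T^2)$. By the log-free density theorem of Thorner and Zaman \cite{ThZ}, the $L$-functions of the lifts with $T\leq X$ have in total $O(X^{C(1-\sigma)})$ zeros in $\Re s\geq\sigma$, $|\Im s|\leq1$. Summing over dyadic ranges of $T$ proves the first assertion.

Let $\phi\in C_c^\infty(1,2)$ be nonnegative with integral $1$, and let $\xi\geq\cL^{0.6}$. We claim that
\[
\sum_p\frac{\lambda(p)^2\log p}p\,\phi\Big(\frac{\log p}\xi\Big)=\xi+O(1).
\]
Write $\lambda(p)^2=1+\lambda(p^2)$. The term $1$ gives $\xi+O(1)$. To the other term apply the explicit formula for $L(s,\operatorname{sym}^2u)$, shifting to $\Re s=-1/2$. Prime powers and the new contour contribute $O(1)$. A zero $\rho$ contributes
\[
-\xi\int\phi(v)e^{(\rho-1)\xi v}dv\ll_A\xi(\xi|\rho-1|)^{-A}.
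\]
Since $u$ is typical, $\xi|\rho-1|\geq\xi^{1/12}$. There are $O(\log(T+|t|))$ zeros with $|\Im\rho-t|\leq1$, so the claim follows. Now divide it by $\xi^2$ and integrate over $\cL^{0.6}\leq\xi\leq\frac12\log Q$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $\sA$ be a bounded Hermitian matrix whose index set is divided into finite blocks $\Omega_j$, $j\in\mz$. Suppose its entries between $\Omega_j$ and $\Omega_{j'}$ vanish for $|j-j'|>1$. For an integer $r\geq1$ put
\[
\tau_j=\sum_{\omega\in\Omega_j}\sA^{2r}(\omega,\omega)\geq0.
\]
If $v$ is supported on blocks with $\tau_j\leq\Lambda^{2r}$, then $\|\sA v\|\leq\sqrt3\Lambda\|v\|$.
\end{lemma}
\begin{proof}
For a unit vector $v$ supported on $\Omega_j$, Jensen's inequality and positivity give $\|\sA v\|^{2r}\leq\langle\sA^{2r}v,v\rangle\leq\tau_j$. For general $v$, each block of $\sA v$ receives contributions from at most three blocks of $v$.
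\end{proof}

\subsection{Sieve bounds}
In this subsection
\[
1000\leq w\leq\log\cL,\qquad z=T^{1/w},\qquad T^{1/4}\leq N\leq T^{3/2}.
\]
Let $n_z$ be the largest divisor of $n$ composed of primes up to $z$. Call $n$ \emph{regular} if $n_z\leq T^{1/100}$. It is important that the following bounds lose no power of $\cL$.

\begin{lemma}\label{lem:tail}
The sum of $a(n)^2$ over irregular $n\leq N$ is $O(Ne^{-cw\log w})$.
\end{lemma}
\begin{proof}
By \eqref{eq:squarefull} we may assume $n/n_1\leq T^{1/1000}$. Then \eqref{eq:logs} shows that the sum of $\log p\log p'$ over $pp'|n_1$ with $p,p'\leq z$ is $\gg\cL^2$. Each cofactor $m=n/pp'$ has $m_z>T^{1/200}$. Apply \eqref{eq:twoprimes}, and then Rankin's trick with exponent $\sigma=\log w/(2\log z)$. By \eqref{eq:primes} the result is
\[
\ll NT^{-\sigma/200}\exp\Big(\sum_{p\leq z}\frac{\lambda(p)^2(p^\sigma-1)}p\Big).
\]
Here $p^\sigma-1\leq\sqrt w\log p/\log z$, and H\"older's inequality gives
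\[
\sum_{p\leq z}\frac{\lambda(p)^2\log p}p\ll(\log z)^{3/4}\cL^{1/4}.
\]
So the bound is $N\exp(-\frac1{400}w\log w+O(w^{3/4}))$.
\end{proof}

Put $\mathfrak S(h)=\prod_{p|h}(1+Cp^{-1/2})$, so that $\sum_{h\leq Y}\mathfrak S(h)\ll Y$. A prime on a sum means that $n$ and $n+h$ are both regular.

\begin{lemma}\label{lem:sieve}
For $1\leq h\leq N$ and any set $\cB$ of integers in $[1,N]$,
\begin{equation}\label{eq:UI}
\sideset{}{'}\sum_{n\in\cB}|a(n)a(n+h)|\ll e^{Cw}\mathfrak S(h)N^{3/4}|\cB|^{1/4}.
\end{equation}
Let $\cP$ be a set of primes up to $z$, let $\mathcal S$ be the set of integers with no factor in $\cP$, and let $Y\leq N$. Then
\begin{equation}\label{eq:sifted}
\frac1{NY}\sum_{h\leq Y}\ \sideset{}{'}\sum_{\substack{n\leq N\\ n,n+h\in\mathcal S}}|a(n)a(n+h)|
\ll e^{Cw}\exp\Big(-\sum_{p\in\cP}\frac{\frac12+\lambda(p)^2}p-\sum_{\substack{p\in\cP\\p\leq Y}}\frac1{4p}\Big).
\end{equation}
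\end{lemma}
\begin{proof}
Fix the values of $n_z$ and $(n+h)_z$, both at most $T^{1/100}$. Then $n$ lies in a progression of modulus at most $T^{1/50}$, whose parameter must avoid at most two classes modulo each $p\leq z$. By the upper bound sieve \cite[Theorem 2.2]{HaRi}, the number of such $n\leq N$ is $O(N)$ times the product of the local densities.

Let $\phi(n)=|\lambda(n)|^2$, or let $\phi(n)=|\lambda(n)|^{4/3}1_{\mathcal S}(n)$. The $p$-adic average of $\phi(p^{v_p(n)})\phi(p^{v_p(n+h)})$ is $1+2(\phi(p)-1)/p+O(p^{-3/2})$ if $p\nmid h$, and $1+O(p^{-1/2})$ if $p|h$. Therefore
\begin{equation}\label{eq:smooth}
\sideset{}{'}\sum_{n\leq N}\phi(n_z)\phi((n+h)_z)\ll N\mathfrak S(h)\exp\Big(2\sum_{p\leq z}\frac{\phi(p)-1}p\Big).
\end{equation}
Since $8\cdot\frac7{64}<1$, we have $\sum_{j\geq1}\lambda(p^j)^8p^{-j}\ll(1+\lambda(p)^8)/p$. Each value $k$ of $n/n_z$ occurs at most $2N/k$ times for $n\leq2N$. Thus \eqref{eq:primes} gives
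\begin{equation}\label{eq:rough}
\sum_{n\leq2N}\lambda(n/n_z)^8\ll Ne^{Cw},\qquad
\frac1{L_1}\ll w\exp\Big(-\sum_{p\leq z}\frac{\lambda(p)^2-1}p\Big).
\end{equation}
H\"older's inequality with exponents $4,2,8,8$ now proves \eqref{eq:UI}.

For \eqref{eq:sifted}, apply H\"older's inequality to the sum over $(n,h)$ with exponents $\frac43,8,8$. In each eighth moment, fix the integer that carries the weight. The other integer lies in $\mathcal S$ and in an interval of length $Y$, so the sieve leaves $O(Y\prod_{p\in\cP,\,p\leq Y}(1-1/p))$ choices for it. This produces the last sum in \eqref{eq:sifted}. Finally combine \eqref{eq:smooth} and \eqref{eq:rough}. The coefficient of $1/p$ in the exponent is $-\frac12-\lambda(p)^2$ for $p\in\cP$. For the other primes it is
\[
\tfrac32(|\lambda(p)|^{4/3}-1)-(\lambda(p)^2-1)\leq0.\qedhere
\]
\end{proof}

\subsection{The exceptional set}\label{sec:exceptional}
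For powers of two $N,Y$ with $T^{1/4}\leq N\leq T$ and $2\leq Y\leq N$, define
\begin{equation}\label{eq:Sdef}
S(N,Y;x)=\frac1N\sum_{N<m\leq2N}\Big|\frac1Y\sum_{m<n\leq m+Y}a(n)n^{-iT}e(nx)\Big|^2.
\end{equation}
If $u$ is typical, set $\cE(u)=\emptyset$. Otherwise let $\cE(u)$ be the set of $x$ for which one of the following holds:
\begin{enumerate}
\item[(i)] $S(N,Y;\pm x)>\cL^{-2}$ for some sign and some such $N,Y$ with $\log Y>\cL^{0.48}$;
\item[(ii)] $|\sum_{n\leq kT/\cL}a(n)^2e(2nx)|>T/\cL$ for some integer $1\leq k\leq\cL^2$.
\end{enumerate}

\begin{lemma}
The set $\cE$ has Hausdorff dimension zero.
\end{lemma}
\begin{proof}
We work modulo $1$. If the points $x_i$ are $1/Y$-separated, the large sieve gives $\sum_iS(N,Y;x_i)\ll\cL$. So (i) confines $x$ to $O(\cL^5)$ arcs of length $O(\exp(-\cL^{0.48}))$. In the same way, by the fourth moment in \eqref{eq:euler}, (ii) confines $x$ to $O(e^{C\sqrt\cL})$ arcs of length $O(1/T)$.

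By Lemma \ref{lem:typical}, for every $s>0$ the sum of the $s$-th powers of the lengths of all these arcs, over all atypical forms, converges. Hence the points in infinitely many $\cE(u_j)$ form a set of dimension zero. So do the rational and Liouville numbers.
\end{proof}

\subsection{Initial developments}
Let $\widetilde\psi$ be the Mellin transform of $\psi$, and set
\[
\gamma(s)=\Big(\frac{\cosh\pi T}{24}\Big)^{1/2}\pi^{-s}\,\Gamma\Big(\frac{\frac12+s+iT}2\Big)\Gamma\Big(\frac{\frac12+s-iT}2\Big).
\]
Inserting \eqref{eq:fourier} in \eqref{eq:parseval}, as in \cite[Section 2]{Y2}, gives $F=\epsilon(G_x+\delta G_{-x})$, where
\begin{equation}\label{eq:G}
G_x(t)=\sum_{n\geq1}\frac{a(n)e(nx)}{n^{1/2+it}}\Phi(n,t),\qquad
\Phi(\xi,t)=\frac1{2\pi i}\int_{(\sigma)}\widetilde\psi(-v)\xi^{-v}\gamma(it+v)\,dv.
\end{equation}
Any fixed $\sigma>-1/2$ is allowed. By Stirling's formula,
\begin{equation}\label{eq:stirling}
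\gamma(\sigma+it)\ll\big((1+|t-T|)(1+|t+T|)\big)^{\sigma/2-1/4}e^{-\frac\pi2\max(0,|t|-T)}.
\end{equation}
From now on implied constants may depend on $x$ and $\psi$.

\section{The bulk range: extracting the main term}\label{sec:bulk}
Here we prove Proposition \ref{prop:bulk}, assuming Proposition \ref{prop:twist}.

\subsection{First steps}
Let $t/T$ lie in the support of $V$, and put $N_t=\sqrt{T^2-t^2}$. Stirling's formula gives $|\gamma(it)|^2=\frac{\pi^2}{6N_t}(1+O(1/T))$. For $|v|\leq T^{1/4}$ it also gives
\[
\gamma(it+v)=\gamma(it)(N_t/2\pi)^v\big(1+O((1+|v|)^2/T)\big).
\]
Taking $\sigma=0$ or $\sigma=2$ in \eqref{eq:G}, we get
\[
\Phi(n,t)=\gamma(it)\psi(N_t/2\pi n)+O(T^{-3/2}(1+n/T)^{-2}).
\]
By \eqref{eq:RS} the error changes $G_x(t)$ by $O(1/T)$, which is negligible. So, up to $o(1)$, the integral in Proposition \ref{prop:bulk} equals
\begin{equation}\label{eq:bulk}
2\sum_{m,n\geq1}\frac{a(m)a(n)}{\sqrt{mn}}J(m,n)\big[\cos2\pi(m-n)x+\delta\cos2\pi(m+n)x\big],
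\end{equation}
where
\[
J(m,n)=\frac\pi{12}\int_{-1}^1\psi\Big(\frac{T\sqrt{1-\tau^2}}{2\pi m}\Big)\psi\Big(\frac{T\sqrt{1-\tau^2}}{2\pi n}\Big)\Big(\frac mn\Big)^{iT\tau}\frac{V(\tau)\,d\tau}{\sqrt{1-\tau^2}}.
\]
This kernel is supported on $m,n\asymp T$, and is $O((1+|m-n|)^{-2})$ by integration by parts. By \eqref{eq:RS}, the terms with $|m-n|=h$ contribute $O((1+h)^{-2})$. We may therefore pass to the limit for each $h$ separately.

For fixed $m-n$, we have $J(m,n)/\sqrt{mn}=T^{-1}\phi(n/T)+O(T^{-2})$ with a fixed $\phi\in C_c^\infty(0,\infty)$. It is thus enough to prove, for fixed $h\geq0$ and $\phi$, that
\begin{align}
\frac1T\sum_na(n)a(n+h)\phi(n/T)&\longrightarrow 1_{h=0}\,\frac6{\pi^2}\int_0^\infty\phi,\label{eq:direct}\\
\frac1T\sum_na(n)a(n+h)e(2nx)\phi(n/T)&\longrightarrow0.\label{eq:reflected}
\end{align}
Indeed, only the diagonal of the first cosine in \eqref{eq:bulk} then survives. Since $2\cdot\frac\pi{12}\cdot\frac6{\pi^2}=\frac1\pi$, it gives the required main term.

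\subsection{The untwisted terms}
The limit \eqref{eq:direct} is a known form of QUE; see \cite[Section 7]{Zhu}, and compare \cite[Appendix A]{GRS}. We recall the deduction.

By \cite{Lin,Sound}, the microlocal lifts of the $u_j$ tend to Liouville measure. Take $g\in C_c^\infty(0,\infty)$ such that $Z=2\pi\rho y<1$ whenever $\rho\in\operatorname{supp}\phi$ and $y\in\operatorname{supp}g$. On the cylinder $\mz\backslash\mh$, consider the operator $\mathsf B=g(y)e(hx)\phi(\partial_x/2\pi iT)$. Then
\[
\langle\mathsf Bu,u\rangle\longrightarrow 2\cdot1_{h=0}\iint\frac{\phi(\rho)g(y)}{\sqrt{1-Z^2}}\frac{dy}y\,d\rho.
\]
For $Z$ in a compact subset of $(0,1)$ we have
\[
K_{iT}(TZ)=\frac{\sqrt{2\pi}\,e^{-\pi T/2}}{\sqrt T(1-Z^2)^{1/4}}\big(\sin(T\Psi(Z)+\tfrac\pi4)+O(1/T)\big),\qquad Z\Psi'(Z)=-\sqrt{1-Z^2}.
\]
Insert this in \eqref{eq:fourier}, and integrate the rapidly oscillating terms by parts. This gives
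\[
\langle\mathsf Bu,u\rangle=\frac{\pi^2}{3T}\sum_na(n)a(n+h)(\phi k_h)(n/T)+o(1),
\]
where
\[
k_h(\rho)=\int g(y)\frac{\cos(h\sqrt{1-Z^2}/\rho)}{\sqrt{1-Z^2}}\frac{dy}y.
\]
Near any given $\rho$ we can choose $g$ so that $k_h\neq0$. A partition of unity proves \eqref{eq:direct}.

\subsection{The twisted off-diagonal terms}\label{sec:off}
Let $h\geq1$. By \eqref{eq:RS} we may replace $\phi$ in \eqref{eq:reflected} by a sharp cutoff $n\leq X$, where $X/T$ is fixed.

Let $0\leq\chi\leq1$ be smooth, equal to $1$ on $(-\infty,\log B]$ and to $0$ on $[\log2B,\infty)$. Replace $a(n)$ by $a_B(n)=a(n)\chi(\log|a(n)|)$, with $a_B(n)=0$ if $a(n)=0$. By \eqref{eq:RS} this affects $O(T/B^2)$ terms. By \eqref{eq:UI}, Lemma \ref{lem:tail} and Cauchy's inequality, the error is
\[
\ll T(e^{Cw}B^{-1/2}+e^{-cw\log w}).
\]
It is an arbitrarily small multiple of $T$ if we fix first $w$ and then $B$ large.

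The function $e^v\chi(v)$ is Schwartz. So, for an integrable $H$ depending only on $\chi$,
\[
a_B(n)=\int_\mr H(\tau)L_1^{-i\tau/2}f_\tau(n)\,d\tau,\qquad f_\tau(n)=\operatorname{sgn}(\lambda(n))|\lambda(n)|^{i\tau},
\]
where $f_\tau(n)=0$ if $\lambda(n)=0$. Each $f_\tau$ is multiplicative and bounded by $1$. Proposition \ref{prop:twist} with $\vartheta=2x$ now proves \eqref{eq:reflected}.

\subsection{The twisted diagonal}
Let $h=0$. If $u$ is atypical, condition (ii) of Section \ref{sec:exceptional} fails. Then \eqref{eq:reflected} follows by freezing $\phi$ on intervals of length $1/\cL$ and summing by parts.

Suppose $u$ is typical, and again use a cutoff $n\leq X$. Let $\cP$ be the set of primes with $\cL^{0.6}<\log p\leq\cL^{0.9}$, and let $\omega(n)$ count the primes of $\cP$ dividing $n$.

Consider first the $n$ with $\omega(n)=0$. By \eqref{eq:RS} and \eqref{eq:squarefull} we may assume $\log n_1\gg\cL$. H\"older's inequality and \eqref{eq:primes} give $\sum_{p\leq U}\lambda(p)^2\log p\ll U\cL^{1/4}$ for $U\leq T^2$. So these $n$ contribute
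\[
\ll\frac1\cL\sum_{\substack{m\leq X\\\omega(m)=0}}a(m)^2\sum_{p\leq X/m}\lambda(p)^2\log p\ll X\cL^{1/4-0.3}=o(X),
\]
by \eqref{eq:euler} and Lemma \ref{lem:typical}.

For the other $n$ we use Ramar\'e's identity
\[
a(n)^2=\sum_{pk=n,\ p\in\cP}\frac{\lambda(p)^2a(k)^2}{1+\omega(k)}.
\]
It holds unless $p^2|n$ for some $p\in\cP$. Such $n$ contribute $o(X)$ to each side, by \eqref{eq:squarefull} and the Hecke relation $\lambda(p)a(n/p)=a(n)+1_{p^2|n}\,a(n/p^2)$.

On a dyadic range $P<p\leq2P$, Cauchy's inequality in $k$ and \eqref{eq:euler} bound the resulting bilinear form by
\[
\ll\Big(Xe^{C\sqrt\cL}\sum_{|j|\leq P}\min\Big(\frac XP,\frac1{\|2jx\|}\Big)\Big)^{1/2}\ll XP^{-1/2}e^{C\sqrt\cL}.
\]
The last step holds because $x$ is Diophantine and $P=X^{o(1)}$. Since $\log P\gg\cL^{0.6}$, the sum over $P$ is $o(X)$. This completes the proof of Proposition \ref{prop:bulk}.

\section{Twisted correlations of multiplicative functions}\label{sec:twist}
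We prove Proposition \ref{prop:twist}. A multiplicative function bounded by $1$ is the mean of a random unimodular one with independent values at prime powers. So we may assume $|f|=|g|=1$.

Fix large integers $s$ and $A$. Next fix a power of two $H$, large in terms of $s,A,h$. Finally let $X\to\infty$. In this section $o(1)$ refers to $H\to\infty$, and $O_H(1)$ denotes a quantity bounded independently of $X,f,g$.

\subsection{The graph}
Divide the primes in $(H,H^A]$ into $J$ dyadic \emph{bins}, in increasing order. Call $m\in\mz$ \emph{marked} if $m=pk$, where $p$ lies in some bin and $k$ has no prime factor in that bin or in an earlier one. Then $p=p(m)$ is unique. The unmarked integers have density at most
\[
\prod_{H<p\leq H^A}\Big(1-\frac1p\Big)+\sum_{\text{bins}}\Big(\sum_{p\in\text{bin}}\frac1p\Big)^2\ll\frac1A+o(1).
\]
Let $\cD$ be the set of products of exactly $s$ distinct primes from each bin. Put
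\[
D=H^A\max\cD,\quad b=\lfloor\sqrt{\log H}\rfloor,\quad r=\lceil(\log H)^3\rceil,\quad Q=sJ+2r+1.
\]
Then $\log D=o(r)$ and $Q\ll(\log H)^3$.

We define a bipartite graph. Its edges are the pairs $(d,m)\in\cD\times\mz$ such that $m$ and $m+h$ are marked and prime to $d$. This edge joins
\[
\text{the left vertex }(dm,\,dp(m))\quad\text{to the right vertex }(d(m+h),\,dp(m+h)).
\]
We call $n$ the \emph{position} of a vertex $(n,E)$. Exactly one bin contains $s+1$ prime factors of $E$. An edge at the vertex has $d=E/p$ for one of these primes, and is determined by it. So all degrees are at most $s+1$.

Consider a walk with vertices $(n_i,E_i)$, whose $i$-th edge has first entry $d_i$. Then
\begin{equation}\label{eq:walk}
E_{i-1}=d_ip_i,\qquad E_i=d_iq_i,\qquad n_i-n_{i-1}=\pm(-1)^ihd_i,\qquad E_i\mid n_i,
\end{equation}
where $p_i,q_i$ are primes and the sign depends on the starting side. We say that $p_i$ leaves and $q_i$ enters at step $i$. The walk is \emph{reduced} if it never backtracks. This means that $p_{i+1}\neq q_i$, or equivalently that $q_i|d_{i+1}$. Step $i$ is \emph{old} if $q_i|E_l$ for some $l<i$, and \emph{new} otherwise.

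We will use the bounds
\begin{equation}\label{eq:qsum}
\sum_q\frac1q\leq2\log A,\qquad\sum_{q\equiv a\ (\mathrm{mod}\ p)}\frac1q\ll\frac{A\log H}H\quad(p>H),
\end{equation}
where $q$ runs over the primes in the bins.

\subsection{Removing short coincidences}
Call an edge \emph{bad} if it begins a reduced walk of length at most $2b$ that has an old step. This is a periodic condition on $m$. We claim that, uniformly in $d$, the $m$ for which $(d,m)$ is bad have density $o(1)$.

Let $i$ be the first old step, and let $l<i$ be maximal with $q_i|E_l$. Then $q_i$ divides $n_l$ and $n_i$, but none of $d_{l+1},\dots,d_i$. Since $q_i>h$, \eqref{eq:walk} gives
\[
\sum_{l<j\leq i}(-1)^jd_j\equiv0\pmod{q_i}.
\]
In particular $l\leq i-2$. The prime $q_{i-1}$ entered at a new step, so it divides $d_i$ and no earlier $d_j$. Hence $q_{i-1}$ lies in one class modulo $q_i$ once the other primes are chosen.

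The primes $p_1,q_1,\dots,q_{i-1}$ are distinct and prime to $d_1=d$. Each imposes one congruence on $m$. There are at most $s$ choices for each of $p_2,\dots,p_{i-1}$, and at most $Q$ choices for each of $p_i$ and $q_i$. By \eqref{eq:qsum} the density is
\[
\ll b(2s\log A)^{2b}Q^2\,\frac{A\log H}H=o(1),
\]
as claimed.

Let $\mathcal G$ be the graph formed by the edges with $1\leq m\leq X$ that are not bad. It has the following property.
\begin{equation}\label{eq:unique}
\parbox{0.85\textwidth}{Given a vertex and a prime $q$, at most one reduced walk of length at most $b$ starts at that vertex and has $q$ entering at its last step.}
\end{equation}
Suppose there were two. If one extends the other, the longer has an old step. Otherwise, go back along the first to the point where they separate, and then forward along the second. This is a reduced walk of length at most $2b$ whose last step is old. In both cases $\mathcal G$ would contain a bad edge.

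Let $M$ be the number of vertices of $\mathcal G$. A vertex $(n,E)$ yields $s+1$ pairs $(E/p,pn/E)$ in $\cD\times[1,2(X+h)]$. It is determined by its side and any one of these pairs. Hence
\begin{equation}\label{eq:vertices}
M\ll X|\cD|/s.
\end{equation}

Let $\sA$ be the Hermitian matrix whose entry from the left end to the right end of an edge $(d,m)$ of $\mathcal G$ is $\overline{f(d)g(d)}e(m\vartheta)$. Let $v$ equal $f(n)$ at left vertices and $0$ at right ones. Let $v'$ equal $g(n)$ at right vertices and $0$ at left ones. By multiplicativity,
\begin{equation}\label{eq:form}
\sum_{m\leq X}f(m)g(m+h)e(m\vartheta)=\frac{v^{\mathsf T}\sA v'}{|\cD|}+O\big((A^{-1}+o(1))X\big)+O_H(1).
\end{equation}

\subsection{The trace}
Expand $\operatorname{tr}\sA^{2r}$ as a sum over closed walks, and fix everything except $n_0$. The permitted $n_0$ form the intersection of an interval with a periodic set whose period does not depend on $X$. The product of the entries is a unimodular constant times $e(\pm\vartheta n_0\sum_i(-1)^i/d_i)$. Since $\vartheta$ is irrational, the sum over $n_0$ is $O_H(1)$ unless
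\begin{equation}\label{eq:balance}
\sum_i(-1)^i/d_i=0.
\end{equation}
Call a walk \emph{balanced} if \eqref{eq:balance} holds.

\begin{lemma}\label{lem:count}
For $r\leq k\leq2r$, the number of balanced reduced walks of length $k$ in $\mathcal G$ is at most $M2^k(s+1)^{3k/4}+X+O_H(1)$.
\end{lemma}
\begin{proof}
At most $Q$ primes occur in a walk. Suppose first that at least $k/4$ steps are old. Cut the walk into $\lceil k/b\rceil$ segments of length at most $b$, and record the place of the last old step in each, if there is one. The prime entering at that step occurred before the segment began, because $\mathcal G$ has no bad edges. So there are at most $Q$ choices for it. By \eqref{eq:unique}, it determines the segment up to that step. At least $k/4$ steps are determined in this way, and each other step has at most $s+1$ choices. The number of these walks is at most
\[
M((b+1)Q)^{k/b+1}(s+1)^{3k/4}\leq M2^k(s+1)^{3k/4}.
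\]

Now suppose fewer than $k/4$ steps are old. Call step $i$ \emph{final} if $p_i\nmid E_l$ for all $l\geq i$. If step $i$ is not final, the next entry of $p_i$ is an old step, and different $i$ give different old steps. Hence there are at least $k/2-2$ indices $i$ such that step $i$ is new and step $i+2$ is final.

For such $i$ put $p=p_{i+2}$. It divides $d_{i+1}$ and no later $d_l$. Multiplying \eqref{eq:balance} by $p$ gives
\[
\sum_{l\leq i+1,\ p|d_l}(-1)^l(d_l/p)^{-1}\equiv0\pmod p.
\]
The prime $q_i$ divides $d_{i+1}$ and no earlier $d_l$. If $q_i=p$, the sum has a single term, which is impossible. So $p|d_i$, and the congruence confines $q_i$ to at most one class modulo $p$.

Number the primes in order of appearance, beginning with those of $E_0$. The \emph{pattern} of the walk is the list of the numbers of all $p_i$ and $q_i$. There are at most $Q^{2k}$ patterns. Given the pattern, the modulus and class just found for $q_i$ depend only on primes that appeared before $q_i$. There are at most $2D$ choices for $E_0$ and the starting side. Each prime entering at a new step imposes one congruence on $n_0\leq2DX$. Summing over these primes from last to first by \eqref{eq:qsum}, we get at most
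\[
4D^2XQ^{2k}(2\log A)^k\Big(\frac{CA\log H}H\Big)^{k/2-2}+O_H(1)\leq X+O_H(1)
\]
walks.
\end{proof}

Cancelling backtracks preserves \eqref{eq:balance}. A given reduced walk of length $2t$ arises from at most $4^r(s+1)^{r-t}$ walks of length $2r$. Indeed, in the covering tree exactly $r-t$ steps lead away from the endpoint, and the others are forced. We use Lemma \ref{lem:count} for $t\geq r/2$, and the trivial bound $M(s+1)^{2t}$ for $t<r/2$. This gives
\[
\operatorname{tr}\sA^{2r}\ll r16^r(s+1)^{3r/2}DX+O_H(1).
\]

Apply Lemma \ref{lem:local} with $\Lambda=8(s+1)^{3/4}$, grouping the vertices by position into intervals of length $hD$. Each block has at most $2hD^2$ vertices. The number of blocks with $\tau_j>\Lambda^{2r}$ is $O(r4^{-r}DX)+O_H(1)$. So the edges meeting these blocks number $o(1)X+O_H(1)$. The other edges contribute $O(\Lambda M)$ to $v^{\mathsf T}\sA v'$. By \eqref{eq:vertices} and \eqref{eq:form},
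\[
\limsup_{X\to\infty}\ \sup_{f,g}\frac1X\Big|\sum_{m\leq X}f(m)g(m+h)e(m\vartheta)\Big|\ll s^{-1/4}+A^{-1}+o(1).
\]
Letting $H\to\infty$, and then $s,A\to\infty$, proves Proposition \ref{prop:twist}.

\section{The edge range}\label{sec:edge}
Here we prove Proposition \ref{prop:edge}, assuming Proposition \ref{prop:bilinear}.

\subsection{Statement of results}
\begin{lemma}\label{lem:short}
Let $x$ be Diophantine and $x\notin\cE(u)$. For all $N,Y$ as in \eqref{eq:Sdef},
\[
S(N,Y;\pm x)\ll(\log Y)^{-1.01}+Y^{-1}(T/N)^{0.51}.
\]
\end{lemma}

\begin{proof}[Deduction of Proposition \ref{prop:edge}]
Since $|F|$ is even, we take $t>0$. The range $t\geq(1+\eta)T$ is negligible, by \eqref{eq:stirling} with $\sigma=1$ and the decay of $\widetilde\psi$. For dyadic $1\leq\Delta\leq2\eta T$ put
\[
I=\{t:\Delta\leq1+|t-T|<2\Delta\},\qquad N_0=\sqrt{T\Delta},\qquad W=\sqrt{T/\Delta}.
\]
It is enough to show that
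\begin{equation}\label{eq:window}
\int_I|G_{\pm x}(t)|^2dt\ll(\log W)^{-1.01},
\end{equation}
since the sum of this over $\Delta$ is $O((\log(1/\eta))^{-0.01})$. We treat $G_x$.

Take $f\in L^2(I)$ of norm one. Then $\int_IfG_x=\sum_nc(n)b(n)$, where
\[
c(n)=a(n)n^{-iT}e(nx),\qquad b(\xi)=\xi^{-1/2}\int_If(t)\xi^{-i(t-T)}\Phi(\xi,t)\,dt.
\]
Insert \eqref{eq:G}. Minkowski's inequality in $v$, Plancherel's theorem in $t$, and \eqref{eq:stirling} give
\[
\int_0^\infty\big(|b(\xi)|^2+\Delta^{-2}|\xi b'(\xi)|^2\big)\xi^{2\sigma}d\xi\ll N_0^{2\sigma-1}.
\]
Split $b$ smoothly into pieces $b_N$ supported on $(N,4N)$, where $N=\rho N_0$ is a power of two. Choose $\sigma=-0.45$ if $\rho\leq1$, and $\sigma=3/2$ otherwise. With $R=\min(\rho^{1.9},\rho^{-2})$ we get
\begin{equation}\label{eq:b}
\int|b_N'|^2\ll\frac{R}{N(W\rho)^2},\qquad\sum_n|b_N(n)|^2\ll\frac RN\Big(1+\frac1{W\rho}\Big).
\end{equation}
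Note that $T/N=W/\rho$. By \eqref{eq:RS}, \eqref{eq:b} and Cauchy's inequality, the pieces with $\rho<W^{-0.4}$ or $\rho>W^{0.4}$ contribute $O(W^{-0.02})$ to $\sum c(n)b(n)$.

For the other pieces, let $Y$ be the largest power of two not exceeding $W^{0.55}$. Then $T^{0.3}\leq N\leq T/2$ and $2\leq Y\leq N$. Replace $b_N(n)$ by the average of $b_N(n-h)$ over $1\leq h\leq Y$. Since
\[
\sum_n|b_N(n)-b_N(n-h)|^2\leq h^2\int|b_N'|^2,
\]
we obtain
\begin{align*}
\Big|\sum_nc(n)b_N(n)\Big|^2&\ll R\Big(S(N,Y;x)+S(2N,Y;x)+\frac{Y^2(W/\rho)^{0.51}}{(W\rho)^2}\Big)\\
&\ll R(\log W)^{-1.01}+W^{-0.04},
\end{align*}
by Lemma \ref{lem:short}. There are $O(\log W)$ such pieces, and $\sum_N\sqrt R\ll1$. This proves \eqref{eq:window} by duality.
\end{proof}

\subsection{Proof of Lemma \ref{lem:short}}
We treat $+x$. Put $\ell=\log Y$. By \eqref{eq:RS} we may assume that $Y$ is large. By the definition of $\cE(u)$ we may assume that $\ell\leq\cL^{0.48}$ or that $u$ is typical. Set
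\[
\varepsilon=10^{-3},\qquad K=\ell^4,\qquad w=\frac{\log\ell}{\sqrt{\log\log\ell}}.
\]
Then $e^{Cw}=\ell^{o(1)}$, and the bound in Lemma \ref{lem:tail} is $O(N\ell^{-100})$. Let $P_1,P_2$ be the largest powers of two with
\[
\log P_1\leq\ell^\varepsilon,\qquad\log P_2\leq\min\big(\ell^{10},(\cL\ell)^{1/2-\varepsilon}\big).
\]
Note that $P_2\leq z$.

If $K\leq\sqrt\cL$, call $n$ \emph{dominated} if it has a prime factor above $NT^{-1/K}$. If $K>\sqrt\cL$, no integer is dominated. Let $\nu$ be the indicator of the integers that are not dominated. We claim that
\begin{equation}\label{eq:nondom}
\sum_{n\leq6N/q}\nu(n)a(n)^2\ll K^2Nq^{-9/10}\qquad(q\geq1).
\end{equation}
If $K>\sqrt\cL$ or $q\geq\cL^{10}$, this follows from \eqref{eq:euler}. Otherwise \eqref{eq:euler} and \eqref{eq:squarefull} let us discard the $n$ with $n\leq NT^{-1/4K}$ or $n/n_1>T^{1/4K}$. For the remaining $n$, the sum in \eqref{eq:logs} with $s=n_1$ is $\gg\cL^2/K$. Then \eqref{eq:twoprimes} gives the bound $O(KN/q)$.

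We divide the $n\leq3N$ into three classes, and use the triangle inequality for $S^{1/2}$.

\subsubsection*{Dominated integers}
The irregular $n$ contribute $O(\ell^{-100})$ to $S$. For the regular $n$ we open the square. The diagonal is $O(Y^{-1}(T/N)^{0.51})$ by \eqref{eq:RS}. A dominated $n\leq3N$ has no prime factor in $(3T^{1/K},z]$. So by \eqref{eq:sifted} the off-diagonal terms contribute $O(e^{Cw}(w/K)^{1/2})=O(\ell^{-3/2})$.

\subsubsection*{Undominated integers with no prime factor in $(P_1,P_2]$}
The irregular terms and the diagonal are bounded as before. We have $\log\min(Y,P_2)\gg\ell^{1-2\varepsilon}$. So \eqref{eq:sifted} bounds the off-diagonal terms by
\[
\ll(\log P_2)^{-1/2}\ell^{-1/4+2\varepsilon}\Pi,\qquad\Pi=\exp\Big(-\sum_{P_1<p\leq P_2}\frac{\lambda(p)^2}p\Big).
\]
If $\log P_2\asymp\ell^{10}$, this is $O(\ell^{-5})$. Otherwise it is $O(\cL^{-1/4+3\varepsilon}\ell^{-1/2}\Pi)$. When $\ell\leq\cL^{0.48}$, this is $O(\ell^{-1.01})$ because $\Pi\leq1$. When $\ell>\cL^{0.48}$, the form is typical, and $\Pi\ll\cL^{0.6}/\log P_2$ by Lemma \ref{lem:typical}. The bound is then $O(\cL^{-0.14}\ell^{-1})$, which is also acceptable.

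\subsubsection*{The remaining integers}
Let $P_1\leq P<P_2$ be a power of two. Let $c_P(n)$ equal $\nu(n)a(n)n^{-iT}$ if the least prime factor of $n$ above $P_1$ lies in $(P,2P]$, and $0$ otherwise. There are $O(\ell^{10})$ values of $P$, so it is enough to show that each $c_P$ contributes $O(\ell^{-100})$.

Put $Y'=\min(Y,P/2)$, which divides $Y$. By Cauchy's inequality the contribution of $c_P$ is at most
\begin{equation}\label{eq:cP}
\frac1N\sum_{N<m\leq3N-Y'}\Big|\frac1{Y'}\sum_{m<n\leq m+Y'}c_P(n)e(nx)\Big|^2.
\end{equation}
Let $\omega$ now count prime factors in $(P,2P]$. For $p$ in this range put $\alpha_p=\lambda(p)p^{-iT}$. Put
\[
\beta_k=\frac{\nu(k)a(k)k^{-iT}}{1+\omega(k)}
\]
if $k\leq3N/P$ has no prime factor in $(P_1,P]$, and $\beta_k=0$ otherwise. For $n\leq3N$ we have $c_P(n)=(\alpha*\beta)(n)$, unless $p^2|n$ for some $p\in(P,2P]$.

Since $1+\omega(n/p)\geq\omega(n)$, the Hecke relation bounds both $|(\alpha*\beta)(n)|^2$ and $\sum_{pk=n}|\alpha_p\beta_k|^2$ by
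\[
2\nu(n)\Big(a(n)^2+\sum_{p^2|n,\ P<p\leq2P}a(n/p^2)^2\Big).
\]
Thus \eqref{eq:nondom}, with $q=1$ and with $q=p^j$ for $j\geq2$, gives
\[
\|\alpha\|_2^2\|\beta\|_2^2\ll K^2N,\qquad\sum_{n\leq3N}|c_P(n)-(\alpha*\beta)(n)|^2\ll K^2NP^{-1/3}.
\]

Our choice of $P_1$ and $P_2$ ensures that Proposition \ref{prop:bilinear} applies with parameters $Y',P,3N$. The $m\notin\cB$ therefore contribute $O(K^2(Y'^{-\kappa}+P^{-1/3}))$ to \eqref{eq:cP}. For $m\in\cB$, remove the irregular $n$ and open the square. By Lemma \ref{lem:tail}, \eqref{eq:nondom} and \eqref{eq:UI}, these $m$ contribute
\[
\ll\ell^{-100}+K^2/Y'+e^{Cw}Y'^{-1/4}.
\]
Since $Y'\gg\exp(\ell^\varepsilon)$, all these bounds are $O(\ell^{-100})$. This proves Lemma \ref{lem:short}.

\section{Bilinear forms with a long prime factor}\label{sec:bilinear}
We prove Proposition \ref{prop:bilinear}. Throughout, $p,p',p_i$ denote primes in $(P,2P]$.

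\subsection{The Diophantine input}
Put $k(h)=Y^{-1}\max(0,1-|h|/Y)e(hx)$. Then $|k(h)|\leq1/Y$ and $\sum_h|k(h)|=1$. Also
\[
\widehat k(\xi):=\sum_hk(h)e(h\xi)=\Big|\frac1Y\sum_{h=1}^Ye(h(x+\xi))\Big|^2\geq0.
\]

\begin{lemma}\label{lem:dioph}
There is $0<\kappa_1\leq1/2$, depending on $x$, such that $\sum_p\widehat k(p\theta)/p\leq Y^{-\kappa_1}$ for all $\theta\in\mr$, provided $Y$ is large and $P\geq2Y$.
\end{lemma}
\begin{proof}
The primes with $\|x+p\theta\|>Y^{-1/2}$ contribute at most $1/Y$. Suppose that $\delta P$ integers $n\in(P,2P]$ satisfy $\|x+n\theta\|\leq Y^{-1/2}$. We may assume $\delta\geq Y^{-1/10}$.

Two of these integers differ by some $1\leq q\leq2/\delta$. So $q\theta\equiv\theta'\pmod1$ with $|\theta'|\leq2Y^{-1/2}$. All of them satisfy $\|qx+n\theta'\|\leq\rho$, where $\rho=2\delta^{-1}Y^{-1/2}$. If $\theta'\neq0$, this inequality has $O(\rho P+\rho/|\theta'|)$ solutions in $(P,2P]$. Since $\rho=o(\delta)$, we conclude in all cases that $|\theta'|P\ll\rho/\delta$. Hence
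\[
\delta^\mu\ll\|qx\|\ll\delta^{-2}Y^{-1/2},
\]
so that $\delta\ll Y^{-1/(2\mu+4)}$.
\end{proof}

\subsection{Passing to a banded matrix}
Let $\Omega=\{(n,p):n\in\mz,\ p|n\}$. On $\ell^2(\Omega)$ define
\[
(\mathsf Uv)(n,p)=\frac1Y\sum_{h=1}^Ye(hx)v(n-ph,p),\qquad
(\mathsf Jv)(n,p)=\sum_{p'|n,\ p'\neq p}v(n,p'),
\]
and put $\sA=\mathsf U^*\mathsf J\mathsf U$. This matrix is Hermitian, and it connects only points whose first coordinates differ by at most $2PY$.

Let $b_0$ be a unit vector supported on $[1,N]\setminus\cB$, and put
\[
b(n)=\frac1Y\sum_{h=1}^Ye(hx)b_0(n-h).
\]
By duality and Cauchy's inequality in $k$, the proposition follows from
\begin{equation}\label{eq:dual}
\sum_k\Big|\sum_p\alpha_pb(pk)\Big|^2\ll Y^{-\kappa}\|\alpha\|_2^2.
\end{equation}
Since $p>Y$, we have $\sum_k|b(pk)|^2\leq1/Y$. So the diagonal terms are acceptable.

For $p\neq p'$ set $n=pp'k$. Then
\[
\alpha_pb(pk)\,\overline{\alpha_{p'}b(p'k)}=\overline{\alpha_{p'}}\,b(n/p')\cdot\overline{\overline{\alpha_p}\,b(n/p)}.
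\]
Hence the off-diagonal part of \eqref{eq:dual} equals $\langle\sA v,v\rangle$, where $v(pm,p)=\overline{\alpha_p}b_0(m)$. Note that $\|v\|=\|\alpha\|_2$.

\subsection{The trace}
Take $\kappa=\kappa_1/100$ and $r=\lceil20\kappa_1^{-1}\log P/\log Y\rceil$. For large $Y$, the hypotheses imply
\begin{equation}\label{eq:r}
(2r)^2\leq Y^{\kappa_1/2},\qquad P^{3r}\leq N.
\end{equation}
Divide $\Omega$ into blocks by cutting the first coordinate into intervals of length $2PY$. Let $I$ be the union of those intervals that meet $[1,2PN]$, so that $|I|\ll PN$.

Expand the diagonal entries of $\sA^{2r}$, and fix all primes and shifts. The conditions on the starting point are then either inconsistent, or define one class modulo the product of the distinct primes that occur. Summing over the starting point, and combining the two shifts attached to each prime, gives
\begin{equation}\label{eq:trace}
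\sum_{\text{blocks in }I}\tau_j=|I|\,\Theta+O(P^{2r}),\qquad
\Theta=\sum\frac{k(h_1)\cdots k(h_{2r})}{\operatorname{lcm}(p_1,\dots,p_{2r})}.
\end{equation}
Here the sum is over primes $p_i$, with $p_i\neq p_{i+1}$ cyclically, and integers $h_i$ such that
\begin{equation}\label{eq:constraints}
\sum_ip_ih_i=0,\qquad p_i\ \Big|\sum_{i<l<i'}p_lh_l\quad\text{whenever }i<i'\text{ and }p_i=p_{i'}.
\end{equation}

Partition the indices according to equality of the primes. There are at most $(2r)^{2r}$ partitions. Fix one, and note that $\sum_p1/p\leq1$.

Suppose it has at most $r$ singletons. Then at least $r/2$ indices $i'$ are not the first in their class. For each of them, \eqref{eq:constraints} determines $h_{i'-1}$ modulo $p_{i'}$ in terms of the primes and the earlier shifts, because $p_{i'-1}\neq p_{i'}$. As $p_{i'}>2Y$, at most one value of $h_{i'-1}$ is possible. Summing over the shifts from last to first, we see that this partition contributes at most $Y^{-r/2}$.

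Suppose instead that there are more than $r$ singletons. Fix the primes and shifts at the other indices; their total absolute weight is at most $1$. Detect \eqref{eq:constraints} by averaging over additive characters. All the moduli are among the fixed primes. So each singleton $l$ acquires a factor $e(p_lh_l\theta_l)$, where $\theta_l$ does not depend on the primes or shifts at the singletons. Summing over $h_l$ gives $\widehat k(p_l\theta_l)$. We now take absolute values and drop the condition that the primes be distinct. By Lemma \ref{lem:dioph}, this partition contributes at most $Y^{-\kappa_1r}$.

By \eqref{eq:r} and \eqref{eq:trace}, we conclude that $\sum\tau_j\ll PNY^{-\kappa_1r/2}$. Put $\Lambda=Y^{-\kappa_1/8}$. The number of blocks in $I$ with $\tau_j>\Lambda^{2r}$ is
\[
\ll PNY^{-\kappa_1r/4}\leq NP^{-4}.
\]
Let $\cB$ be the set of $m\in[1,N]$ such that $(pm,p)$ lies in one of these blocks for some $p$. It does not depend on $\alpha$ or $\beta$. Each block accounts for $O(PY)$ values of $m$, so $|\cB|\leq N/Y$. The vector $v$ is supported on the other blocks, and Lemma \ref{lem:local} gives $|\langle\sA v,v\rangle|\leq\sqrt3\Lambda\|\alpha\|_2^2$. This proves \eqref{eq:dual} and Proposition \ref{prop:bilinear}. The proofs of Theorems \ref{thm:main} and \ref{thm:typical} are now complete.

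\section{Corollary \ref{cor:signs}}\label{sec:signs}
We use the autocorrelation argument of \cite{JJ,Y2}. Let $\psi\geq0$ be nonzero and supported in $(y_1,y_2)$, and put $f(y)=\psi(y)u(x+iy)$. Propositions \ref{prop:bulk} and \ref{prop:edge} allow the test function $V(\tau)=e^{-i\pi\tau}$. So
\[
\int_0^\infty f(y)f(ye^{\pi/T})\frac{dy}y=\int_\mr|F(t)|^2e^{-i\pi t/T}\frac{dt}{2\pi}\longrightarrow J_0(\pi)\int_0^\infty\psi^2(y)\frac{dy}y.
\]
Since $J_0(\pi)<0$, the function $f$ takes both signs once $T$ is large. Applying this to any fixed number of disjoint subintervals of $(y_1,y_2)$ proves the corollary.

\end{document}
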